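\documentclass[12pt]{amsart}

\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{amsmath}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Mac}{\mathfrak{M}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\veff}{v^{\mathrm{eff}}}

\begin{document}

\title[Generalized hydrodynamics of the $q$-Boson system]
{Generalized hydrodynamics of \\ the quantum $q$-Boson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the quantum $q$-Boson system obeys generalized hydrodynamics on the Euler scale.
The only assumption on the initial state is a law of large numbers for the conserved densities.
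The proof determines how the Plancherel transform of the Bethe wave functions
acts on macroscopic observables when the number of particles tends to infinity.
\end{abstract}

\maketitle


\section{Introduction}

In this article we derive the equations of generalized hydrodynamics for
the quantum $q$-Boson system of Bogoliubov, Izergin and Kitanine \cite{BIK}
from its Schr\"odinger equation.

The system consists of $k$ bosons on $\Z$.
Fix $0<q<1$ and set $[m]:=(1-q^{m})/(1-q)$.
Let $b_{x}$ be the operator which removes a particle from the site $x$ with amplitude $\sqrt{[m]}$,
where $m$ is the number of particles on that site. The Hamiltonian is
\begin{align}
H=\sum_{x \in \Z}\left(b_{x+1}^{*}b_{x}+b_{x}^{*}b_{x+1}\right).
\label{eq:H}
\end{align}
It is an integrable lattice version of the Bose gas with repulsive delta interaction.
Its generalized eigenfunctions are labelled by rapidities $\theta_{1}, \ldots, \theta_{k}$ on the circle,
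and the conserved charges $Q_{a}=\sum_{j}e^{\ii a\theta_{j}}$ are sums of local densities.

Our starting point is the paper of Takeyama \cite{T}.
To a module over the Hecke algebra and a parameter $\alpha$ he attached
a discrete Hamiltonian and its Bethe wave functions.
The value $\alpha=-(1-q)$ yields a multi-species version of the Markov process of Sasamoto and Wadati \cite{SW}.
The value $\alpha=0$ with the trivial module yields, up to a diagonal change of basis,
one of the two mutually adjoint halves of \eqref{eq:H}.
He proposed to study the dynamics through a Plancherel theory of the wave functions.
Plancherel theorems are available both for one species \cite{DE, BCPS} and for several species \cite{BW}.
They solve the dynamics for each fixed $k$.
However, a wave function has $k!$ terms, and these theorems alone do not tell us how
$k$ particles spread over order $k$ sites behave after a time of order $k$.

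For quantum integrable systems the answer was predicted by
Castro-Alvaredo, Doyon and Yoshimura \cite{CDY} and by Bertini, Collura, De Nardis and Fagotti \cite{BCDF}.
Their theory, generalized hydrodynamics, describes the system by
the density $\rho(t, x, \theta)$ of rapidities at the macroscopic point $x$.
For the $q$-Boson system it asserts that
\begin{align}
&\partial_{t}\rho+\partial_{x}(\veff\rho)=0,
\label{eq:GHD} \\
&\veff(\theta)=v(\theta)+\int K(\theta-\theta')\,\rho(\theta')
\left(\veff(\theta')-\veff(\theta)\right)d\theta'.
\label{eq:veff}
\end{align}
Here $v$ is the velocity of a single particle, $d\theta$ is the Haar measure of total mass one, and
\begin{align*}
K(\theta):=\frac{1-q^{2}}{1-2q\cos\theta+q^{2}}=\sum_{n \in \Z}q^{|n|}e^{\ii n\theta}.
\end{align*}
The physical derivation assumes that the system stays in local equilibrium.

We prove the prediction without that assumption.
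Suppose only that the conserved densities of the initial state satisfy a law of large numbers on the scale $k$.
Then they satisfy a law of large numbers at every time $kt$,
and the limit is the unique solution of an integrated form of \eqref{eq:GHD} and \eqref{eq:veff}
(Theorem \ref{thm:main} and Corollary \ref{cor:PDE}).
The result holds for all $0<q<1$, for all $t$, and for every Hamiltonian $\sum_{j}E(\theta_{j})$ with $E$ of class $C^{1}$.
The initial profile may be discontinuous and may contain condensates.
We treat one species only. Higher dimensional Hecke modules lead to the nested Bethe ansatz, which we do not consider.

Equations of this type have been proved for classical systems, namely
hard rods \cite{BDS} and the box-ball system \cite{CS},
and Aggarwal \cite{A} established the effective velocities of the Toda lattice in thermal equilibrium.
For interacting quantum systems, Borsi, Pozsgay and Pristy\'ak \cite{BPP} computed the mean currents in eigenstates,
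and Doyon \cite{D} proved a projection formula for linearized Euler dynamics
in terms of an abstract space of charges.
To our knowledge, the nonlinear Euler limit had not been proved for
any quantum integrable system which does not reduce to free particles.

The proof goes as follows.
The Plancherel transform identifies the system with $k$ free fermions, whose positions $y_{j}$ evolve linearly in time.
We show that, on macroscopic observables and in operator norm, the transform is the change of variables
\begin{align}
y=x+\int_{x'\le x}K(\theta-\theta')\,\rho(dx'\,d\theta')
\label{eq:scattering}
\end{align}
up to a conserved shift (Theorem \ref{thm:scattering}).
That \eqref{eq:scattering} linearizes generalized hydrodynamics was found by Doyon, Spohn and Yoshimura \cite{DSY},
and H\"ubner and Doyon \cite{HD} used it to solve the equation as a fixed point problem.
Doyon and H\"ubner \cite{DH} obtained it for the delta Bose gas by
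a formal stationary phase argument applied to the Bethe wave functions.
Our contribution is a way to control the sum over permutations.
We introduce operators which displace a single particle inside the Bethe sum,
and prove that they are bounded uniformly in $k$ and almost local.
The one-body observables of the free fermions turn out to be convergent series in these operators.

In Section \ref{sec:displacement} we recall the Bethe wave functions and study the displacement operators.
In Section \ref{sec:macro} we construct a commutative algebra of macroscopic observables and prove the relation \eqref{eq:scattering}.
In Section \ref{sec:GHD} we deduce the hydrodynamic limit and give examples.


\section{Bethe wave functions and displacement operators}\label{sec:displacement}

\subsection{Preliminaries}

Let $\T:=\R/2\pi\Z$, with Haar measure $d\theta$ of total mass one, and write $z_{j}=e^{\ii\theta_{j}}$.
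Constants may depend on $q$, but never on $k$, on the labels of particles or on the configuration.

The set of configurations is $L_{+}:=\{\lambda \in \Z^{k} \,|\, \lambda_{1}\ge \cdots \ge \lambda_{k}\}$.
Thus the particle with label $1$ is the rightmost one.
Let $m_{x}(\lambda)$ be the number of $j$ with $\lambda_{j}=x$, and set
\begin{align*}
w_{\lambda}:=\prod_{x \in \Z}[m_{x}(\lambda)]!=(1-q)^{-k}\prod_{x \in \Z}(q; q)_{m_{x}(\lambda)},
\end{align*}
where $[m]!=[1][2]\cdots[m]$ and $(q; q)_{m}=\prod_{i=1}^{m}(1-q^{i})$. Put
\begin{align*}
c(z, z'):=\frac{z-qz'}{z-z'}, \qquad \Delta_{k}:=\prod_{i<j}|c(z_{i}, z_{j})|^{-2}.
\end{align*}
The function $\Delta_{k}$ is symmetric on $\T^{k}$.
Let $\F_{k}$ be the Hilbert space of symmetric functions on $\T^{k}$ with the norm
$\|h\|^{2}=\frac{1}{k!}\int|h|^{2}\Delta_{k}\,d\theta$, and let $\F_{0}=\mathbb{C}$.
For a continuous function $G$ on $\T^{k}$ we define $R(G) \in \F_{k}$ by
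\begin{align*}
R(G):=\sum_{\pi \in \mathfrak{S}_{k}}\pi\Big(G\prod_{i<j}c(z_{i}, z_{j})\Big).
\end{align*}
For $\nu \in \Z^{k}$ we set $R_{\nu}:=R(z^{\nu})$, which is a symmetric Laurent polynomial.
The functions $R_{\lambda}\,(\lambda \in L_{+})$ are the Bethe wave functions.
They are Hall--Littlewood polynomials up to normalization, and the following Plancherel theorem holds.

\begin{thm}[\cite{M, DE}]\label{thm:Plancherel}
The functions $R_{\lambda} \, (\lambda \in L_{+})$ form a basis of the space of symmetric Laurent polynomials.
The vectors $|\lambda\rangle:=w_{\lambda}^{-1/2}R_{\lambda}$ form an orthonormal basis of $\F_{k}$.
\end{thm}

Hereafter we identify $\F_{k}$ with $\ell^{2}(L_{+})$.
For $a \in \Z$ let $Q_{a}$ be the multiplication by $p_{a}:=\sum_{j}z_{j}^{a}$.
Then $Q_{a}^{*}=Q_{-a}$, $\|Q_{a}\|\le k$ and
\begin{align}
Q_{a}R_{\nu}=\sum_{j=1}^{k}R_{\nu+ae_{j}},
\label{eq:Q}
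\end{align}
where $e_{1}, \ldots, e_{k}$ is the standard basis of $\Z^{k}$.

We write $R_{\nu}$ as a word $\psi_{\nu_{1}}\cdots\psi_{\nu_{k}}$, and call the word ordered if $\nu \in L_{+}$.
For $\nu \in \Z^{k}$ and $\nu' \in \Z^{l}$ we have
\begin{align*}
R_{(\nu, \nu')}=\sum_{|S|=k}R_{\nu}(z_{S})\,R_{\nu'}(z_{S^{c}})\prod_{i \in S, \, j \notin S}c(z_{i}, z_{j}).
\end{align*}
Hence concatenation of words extends to an associative bilinear product.
The substitution $z_{j}\mapsto z_{j}^{-1}$ is unitary and sends
$\psi_{\nu_{1}}\cdots\psi_{\nu_{k}}$ to $\psi_{-\nu_{k}}\cdots\psi_{-\nu_{1}}$.
We call it the \textit{reflection}.

The next lemma is the well-known straightening rule, see \cite[Chapter III]{M} and \cite{J}.

\begin{lem}\label{lem:straighten}
There are constants $\gamma_{n, e}$ such that, for $x<y$,
\begin{align}
\psi_{x}\psi_{y}=q\,\psi_{y}\psi_{x}+\sum_{1\le e\le (y-x)/2}\gamma_{y-x, e}\,\psi_{y-e}\psi_{x+e}.
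\label{eq:straighten}
\end{align}
\end{lem}

\begin{proof}
The function $(z_{2}-qz_{1})c(z_{1}, z_{2})$ is antisymmetric.
Hence $R$ annihilates $(z_{2}-qz_{1})(z_{1}^{x}z_{2}^{y-1}+z_{1}^{y-1}z_{2}^{x})$, that is,
\begin{align*}
\psi_{x}\psi_{y}-q\psi_{y}\psi_{x}=q\psi_{x+1}\psi_{y-1}-\psi_{y-1}\psi_{x+1}.
\end{align*}
For $y=x+1$ this gives $\psi_{x}\psi_{x+1}=q\psi_{x+1}\psi_{x}$.
The general case follows by induction on $y-x$.
\end{proof}

From \eqref{eq:Q} and $\psi_{x}\psi_{x+1}=q\psi_{x+1}\psi_{x}$ we get $Q_{1}=\sum_{x}b_{x+1}^{*}b_{x}$.
Thus the Hamiltonian \eqref{eq:H} is the multiplication by $\sum_{j}2\cos\theta_{j}$.

The following bound plays the role of the Pauli principle.

\begin{lem}\label{lem:creation}
The map $r_{x}: \F_{k}\to \F_{k+1}$, $h \mapsto h\psi_{x}$, satisfies $\|r_{x}\|^{2}\le (1-q)^{-1}$.
\end{lem}

\begin{proof}
For $k=0$ the norm is one. Let $k\ge 1$ and let $h$ be a symmetric Laurent polynomial. We have
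\begin{align*}
(r_{x}h)(z)=\sum_{i=1}^{k+1}h(z_{1}, \ldots, \widehat{z_{i}}, \ldots, z_{k+1})\,z_{i}^{x}\prod_{m\not=i}c(z_{m}, z_{i}).
\end{align*}
For $z'=(z_{1}, \ldots, z_{k-1})$ put $\tilde{h}(z', u):=h(z', u)\,u^{-x}\prod_{m<k}c(z_{m}, u)^{-1}$.
Then $r_{x}^{*}h \in \F_{k-1}$ is the average of $\tilde{h}$ over $u$ on the unit circle.
In the expansion of $\|r_{x}h\|^{2}$ the diagonal terms add up to $\|h\|^{2}$.
The other terms add up to
\begin{align*}
\frac{1}{(k-1)!}\int \tilde{h}(z', u)\,\overline{\tilde{h}(z', u')}\;\frac{c(u, u')}{c(u', u)}\;\Delta_{k-1}(z'),
\end{align*}
where the integral is over $z'$, $u$ and $u'$. Since
\begin{align*}
\frac{c(u, u')}{c(u', u)}=q-(1-q^{2})\sum_{n\ge 1}q^{n-1}(u/u')^{n}
\end{align*}
and each kernel $(u/u')^{n}$ is positive semidefinite, we obtain
\begin{align*}
\|r_{x}h\|^{2}\le \|h\|^{2}+q\|r_{x}^{*}h\|^{2}.
\end{align*}
Induction on $k$ shows that $\|r_{x}\|^{2}\le [k+1]$ on $\F_{k}$.
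\end{proof}

\subsection{Displacement operators}

\begin{defn}
For $1\le j\le k$ and $a \in \Z$ we define the \textit{displacement operator} $X_{j, a}$ by
\begin{align*}
X_{j, a}R_{\lambda}:=R_{\lambda+ae_{j}} \qquad (\lambda \in L_{+}).
\end{align*}
We denote by $\hat{x}_{j}$ the position operator, $\hat{x}_{j}|\lambda\rangle=\lambda_{j}|\lambda\rangle$.
\end{defn}

We have $X_{j, 0}=1$ and $Q_{a}=\sum_{j}X_{j, a}$.
The reflection conjugates $X_{j, a}$ to $X_{k+1-j, -a}$, so it suffices to study the case $a\ge 1$.
By a \textit{displacement} for $(j, a)$ we mean a vector $d \in \Z_{\ge 0}^{k}$
with $\sum_{i}d_{i}=a$ and $d_{i}=0$ for $i>j$.
Its \textit{depth} is $j-\min\{i \,|\, d_{i}>0\}$.
There are at most $(m+1)^{a}$ displacements of depth $m$.

For an interval $I$ of labels, let $V_{I}$ be the isometry
\begin{align*}
V_{I}|\lambda\rangle:=|\lambda_{<I}\rangle\otimes|\lambda_{I}\rangle\otimes|\lambda_{>I}\rangle,
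\end{align*}
where $\lambda$ is cut into the parts with labels before, in and after $I$.
For $j \in I$ let $X_{j, a}^{I}$ be the displacement operator of the same particle in the middle factor.

\begin{prop}\label{prop:local}
Let $a\ge 1$.
\begin{enumerate}
\item The vector $X_{j, a}|\lambda\rangle$ is a linear combination of the vectors $|\lambda+d\rangle$,
where $d$ is a displacement for $(j, a)$.
If $d$ has depth $m$, the absolute value of the coefficient is at most $\Gamma_{a}(m)$,
where $\Gamma_{a}$ decays exponentially.
\item If $|\lambda+d\rangle$ appears, then $\lambda_{j}$ is the leftmost site at which
the occupation numbers of $\lambda$ and $\lambda+d$ differ.
\item There is a sequence $\varepsilon_{a}(\ell)\to 0$ such that
\begin{align*}
\|V_{I}X_{j, a}-X_{j, a}^{I}V_{I}\|\le \varepsilon_{a}(\ell)
\end{align*}
whenever $j \in I$ and all labels outside $I$ are at distance more than $\ell$ from $j$.
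\end{enumerate}
\end{prop}

\begin{proof}
(1)\, We straighten the word $\lambda+ae_{j}$ by applying \eqref{eq:straighten} repeatedly at the leftmost ascent.
At each step we choose either the first term of \eqref{eq:straighten}, which we call a swap,
or one of the others, which we call a squeeze.
A sequence of choices which ends at an ordered word is called a history.

Every word $\nu$ which occurs is of the form $\lambda+d$ with a displacement $d$.
Indeed, if $\nu_{i}<\nu_{i+1}$, then $\nu_{i+1}-\nu_{i}\le d_{i+1}\le a$, and in particular $i+1\le j$.
The two new letters are at least $\nu_{i}\ge \lambda_{i}\ge \lambda_{i+1}$,
and a positive part of $d_{i+1}$ is transferred to $d_{i}$.
It follows also that the procedure terminates, and that a history ending at depth $m$ has at least $m$ steps.

The quantity $\sum_{i}(\nu_{i}^{2}-\lambda_{i}^{2})=\sum_{i}(2\lambda_{i}d_{i}+d_{i}^{2})$
starts at $2a\lambda_{j}+a^{2}$ and is always at least $2a\lambda_{j}$.
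A swap preserves it and a squeeze decreases it.
Hence a history contains at most $a^{2}$ squeezes.
Therefore there are at most $(an+1)^{a^{2}}$ histories with $n$ steps,
and the coefficient of each has absolute value at most $C_{a}q^{n}$.
Summing over $n\ge m$ bounds the coefficient of $R_{\lambda+d}$.
Passing to the orthonormal basis multiplies it by
$(w_{\lambda+d}/w_{\lambda})^{1/2}\le (1-q)^{-a/2}$.

(2)\, The letters after the $j$-th are never changed, and the first $j$ letters stay at least $\lambda_{j}$.
The word $\lambda+ae_{j}$ has fewer letters equal to $\lambda_{j}$ than $\lambda$ has,
and no step increases their number.

(3)\, The part of either operator which belongs to a fixed $d$ is a weighted shift of basis vectors,
so its norm is the supremum of its coefficients.
By (1), the displacements of depth at least $\ell/2$ contribute $o(1)$ as $\ell\to\infty$.

Let $d$ have smaller depth.
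The histories ending at $d$ are the same for $\lambda$ and for $\lambda_{I}$,
because they involve only labels in $I$.
It remains to compare the two normalizing factors. The ratio $w_{\lambda+d}/w_{\lambda}$ is the product of
$(q; q)_{m_{x}(\lambda+d)}/(q; q)_{m_{x}(\lambda)}$ over the at most $2a$ sites $x$ whose occupation changes.
If such a site carries no label outside $I$, its factor is the same for $\lambda$ and $\lambda_{I}$.
Otherwise it carries at least $\ell/2-a-1$ labels of $I$, before and after the displacement,
and its factor is $1+O(q^{\ell/2})$ in both cases.
Summing over $d$ with the help of (1) gives the claim.
\end{proof}

\begin{cor}\label{cor:local}
Fix $a, b \in \Z$.
\begin{enumerate}
\item The sums of the absolute values of the entries in each row and in each column of $X_{j, a}$ are bounded by a constant $C_{a}$.
\item $\|[X_{i, a}, X_{j, b}]\|\to 0$ as $|i-j|\to\infty$, uniformly in $k$.
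\item If $G$ is bounded and uniformly continuous on $\R$, then
$\|[G(\hat{x}_{i}/k), X_{j, a}]\|\to 0$ as $k\to\infty$, uniformly in $i$ and $j$.
\item $\big\|\sum_{j \in I}X_{j, a}-V_{I}^{*}(1\otimes Q_{a}\otimes 1)V_{I}\big\|=o(k)$, uniformly in $I$.
\end{enumerate}
\end{cor}

\begin{proof}
Statements (1) and (3) follow from Proposition \ref{prop:local} (1), since no coordinate changes by more than $|a|$.
For (2), cut the labels halfway between $i$ and $j$.
By Proposition \ref{prop:local} (3), the corresponding isometry approximately intertwines $X_{i, a}$ and $X_{j, b}$
with operators on different tensor factors.
For (4), apply Proposition \ref{prop:local} (3) to all $j \in I$ except the $O(\ell)$ labels near the ends of $I$,
and let $k\to\infty$ and then $\ell\to\infty$.
\end{proof}

The constants above may grow rapidly with $|a|$.
In order to sum over $a$ against $q^{|a|}$ we need a polynomial bound.

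\begin{prop}\label{prop:norm}
It holds that $\|X_{j, a}\|\le C_{0}(1+|a|)$, where $C_{0}:=((1-q)(q; q)_{\infty})^{-1/2}$.
\end{prop}

\begin{proof}
Let $a\ge 1$, and let $\F(x)$ be the closed span of the vectors $|\lambda\rangle$ with $\lambda_{j}=x$.
On $\F(x)$ the operator $X_{j, a}$ is the composition of three maps.

The first sends $R_{\lambda}$ to $R_{\lambda'}\otimes R_{\lambda''}$,
where $\lambda'=(\lambda_{1}, \ldots, \lambda_{j-1})$ and $\lambda''=(\lambda_{j+1}, \ldots, \lambda_{k})$.
It is a contraction because $w_{\lambda'}w_{\lambda''}\le w_{\lambda}$.

The second is $r_{x+a}\otimes 1$, whose norm is at most $(1-q)^{-1/2}$ by Lemma \ref{lem:creation}.
By Lemma \ref{lem:straighten}, the result lies in the closed span of the vectors
$R_{\mu}\otimes R_{\lambda''}$ such that $\mu$ is ordered and $\mu_{j}\ge x$.

The third is the concatenation on this span.
The word $(\mu, \lambda'')$ is ordered, and $w_{(\mu, \lambda'')}/(w_{\mu}w_{\lambda''})$ is a $q$-binomial coefficient,
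which is at most $(q; q)_{\infty}^{-1}$.

Thus the norm of $X_{j, a}$ on $\F(x)$ is at most $C_{0}$.
The image lies in $\F(x)\oplus\cdots\oplus\F(x+a)$, and hence $\|X_{j, a}\|\le C_{0}\sqrt{a+1}$.
\end{proof}

For a continuous function $G$ on $\T^{k}$ we define the operator $[G]$ on the span of the wave functions by
\begin{align*}
[G]R_{\lambda}:=R(z^{\lambda}G) \qquad (\lambda \in L_{+}).
\end{align*}
Then $[z_{j}^{a}]=X_{j, a}$ and $[p_{a}G]=Q_{a}[G]$.
In general the map $G\mapsto [G]$ is not multiplicative.
The next proposition describes a case in which it is.
We say that a monomial $z^{d}$ is \textit{outward from $j$} if $d_{i}\ge 0$ for $i<j$ and $d_{i}\le 0$ for $i>j$.
There is no condition on $d_{j}$.

\begin{prop}\label{prop:outward}
If $z^{d}$ is outward from $j$, then
\begin{align*}
[z^{d}]=X_{j, d_{j}}\left(X_{j+1, d_{j+1}}\cdots X_{k, d_{k}}\right)\left(X_{j-1, d_{j-1}}\cdots X_{1, d_{1}}\right).
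\end{align*}
\end{prop}

\begin{proof}
Let $\lambda \in L_{+}$ and $i<j$.
By Lemma \ref{lem:straighten}, the word $\psi_{\lambda_{1}+d_{1}}\cdots\psi_{\lambda_{i-1}+d_{i-1}}$
is a linear combination of ordered words whose letters are at least $\lambda_{i-1}$.
Each of them, followed by $\psi_{\lambda_{i}}\cdots\psi_{\lambda_{k}}$, is ordered.
Therefore $X_{i, d_{i}}$ acts on
$\psi_{\lambda_{1}+d_{1}}\cdots\psi_{\lambda_{i-1}+d_{i-1}}\psi_{\lambda_{i}}\cdots\psi_{\lambda_{k}}$
by adding $d_{i}$ to the $i$-th letter.
This accounts for the factors with $i<j$.
The factors with $i>j$ are treated in the same way, starting from the other end of the word.
The result is a linear combination of ordered words with $j$-th letter $\lambda_{j}$,
and $X_{j, d_{j}}$ adds $d_{j}$ to that letter.
\end{proof}


\section{Macroscopic observables}\label{sec:macro}

\subsection{A commutative algebra}

Let $\mathfrak{B}$ be the $C^{*}$-algebra of bounded sequences $(A_{k})_{k\ge 1}$ of operators on $\F_{k}$,
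modulo the sequences with $\|A_{k}\|\to 0$.
We use the same symbol for a sequence and its class.
As in the classical treatment of macroscopic observables \cite{He}, averages will commute in the limit.
Define
\begin{align*}
B_{a}(s):=\frac{1}{k}\sum_{j: \, k-j<sk}X_{j, a} \quad (0\le s\le 1), \qquad
Z(s):=\frac{1}{k}\,\hat{x}_{k-\lfloor sk\rfloor} \quad (0\le s<1).
\end{align*}
The parameter $s$ is the fraction of particles counted from the left.

\begin{defn}
We denote by $\Mac$ the closed unital subalgebra of $\mathfrak{B}$ generated by
all $B_{a}(s)$ and all $G(Z(s))$ with $G \in C([-\infty, \infty])$.
\end{defn}

\begin{prop}\label{prop:characters}
The algebra $\Mac$ is a commutative $C^{*}$-algebra.
For each character $\chi$ of $\Mac$ there are a nondecreasing function $x: [0, 1)\to[-\infty, \infty]$ and
a probability measure $\sigma$ on $[0, 1]\times\T$, whose first marginal is the Lebesgue measure, such that
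\begin{align*}
\chi(G(Z(s)))=G(x(s)), \qquad
\chi(B_{a}(s))=\int_{[0, s]\times\T}e^{\ii a\theta}\,d\sigma=:\sigma_{a}(s).
\end{align*}
\end{prop}

\begin{proof}
The generators commute in $\mathfrak{B}$ by Corollary \ref{cor:local} (1), (2) and (3).
Let $s<s'$ and let $f=\sum_{a}f_{a}e^{\ii a\theta}$ be a trigonometric polynomial.
By Corollary \ref{cor:local} (4), the element $\sum_{a}f_{a}(B_{a}(s')-B_{a}(s))$ is represented by
a compression of the multiplication operator $k^{-1}\sum_{j \in I}f(\theta_{j})$, for a suitable interval $I$.
Hence it is self-adjoint if $f$ is real, and positive if $f\ge 0$.
In particular $B_{a}(s)^{*}=B_{-a}(s)$, so $\Mac$ is closed under the adjoint.

By the theorem of Herglotz, the numbers $\chi(B_{a}(s')-B_{a}(s))\,(a \in \Z)$ are
the moments of a positive measure on $\T$ of mass $s'-s$.
These measures are additive in the interval, and they define $\sigma$.
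Finally, $G\mapsto\chi(G(Z(s)))$ is a character of $C([-\infty, \infty])$, and hence the evaluation at a point $x(s)$.
Since $Z(s)\le Z(s')$, we have $x(s)\le x(s')$.
\end{proof}

Set $\widehat{S}_{j, m}:=\sum_{i\not=j}\sgn(i-j)X_{i, m}$.

\begin{lem}\label{lem:block}
Let $a, m_{1}, \ldots, m_{r} \in \Z$ with $r\ge 0$, let $\epsilon \in \{0, 1\}$, and let $G$ be a Schwartz function. Then
\begin{align*}
A:=\frac{1}{k}\sum_{j=1}^{k}\frac{\widehat{S}_{j, m_{1}}}{k}\cdots\frac{\widehat{S}_{j, m_{r}}}{k}\,
X_{j, a}\,G\!\left(\frac{\hat{x}_{j}+\epsilon(k-j)}{k}\right)
\end{align*}
belongs to $\Mac$. With the convention $G(\pm\infty)=0$, it satisfies
\begin{align*}
\chi(A)=\int e^{\ii a\theta}\,G(x(s)+\epsilon s)\prod_{l=1}^{r}\left(2\sigma_{m_{l}}(s)-\sigma_{m_{l}}(1)\right)d\sigma(s, \theta).
\end{align*}
\end{lem}

\begin{proof}
Fix an integer $P$ and put $s_{p}=p/P$.
Divide the labels into the blocks $\{j \,|\, s_{p}k\le k-j<s_{p+1}k\}$ with $0\le p<P$.
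In the $p$-th block we make two replacements.

First we replace $\widehat{S}_{j, m}/k$ by $2B_{m}(s_{p})-B_{m}(1)$.
This changes $A$ by $O(1/P+1/k)$ in norm.

Next we replace the last factor by $G(Z(s_{p})+\epsilon s_{p})$.
For each configuration $\lambda$ the sequence $\lambda_{j}+\epsilon(k-j)$ is monotone in $j$,
and $G$ has bounded variation.
Hence the absolute values of the changes of this factor, summed over $j$, are $O(k/P+1)$ for each $\lambda$.
By Corollary \ref{cor:local} (1), the matrix of the resulting change of $A$ has
absolute column sums $O(1/P+1/k)$ and absolute row sums $O(1)$.
By the Schur test its norm is $O((1/P+1/k)^{1/2})$.

Thus $A$ is the limit in $\mathfrak{B}$, as $P\to\infty$, of the elements
\begin{align*}
\sum_{p=0}^{P-1}\prod_{l=1}^{r}\left(2B_{m_{l}}(s_{p})-B_{m_{l}}(1)\right)
\left(B_{a}(s_{p+1})-B_{a}(s_{p})\right)G(Z(s_{p})+\epsilon s_{p})
\end{align*}
of $\Mac$. Their values at $\chi$ are Riemann sums for the stated integral.
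They converge to it because the factors depending on $s$ have bounded variation.
\end{proof}

For $a\ge 1$ and $x \in \Z$, let $D_{a}(x)$ be the part of the matrix $Q_{a}$ which connects
configurations whose occupation numbers differ at $x$ and agree to the left of $x$.
For example, $D_{1}(x)=b_{x+1}^{*}b_{x}$. Let $D_{0}(x)$ be the number of particles at $x$.
Then $Q_{a}=\sum_{x}D_{a}(x)$, and we call $D_{a}(x)$ the \textit{conserved densities}.
By Proposition \ref{prop:local} (2) we have $D_{a}(x)=\sum_{j}X_{j, a}\mathbf{1}\{\hat{x}_{j}=x\}$.
The straightening rule shows that $D_{a}(x)$ involves only the sites $x, \ldots, x+a$.
For $g \in C_{c}(\R)$ and $a\ge 0$ we set
\begin{align*}
Q_{a}[g]:=\frac{1}{k}\sum_{x \in \Z}g(x/k)D_{a}(x)=\frac{1}{k}\sum_{j=1}^{k}X_{j, a}\,g(\hat{x}_{j}/k).
\end{align*}

Given a character $\chi$, let $\rho_{\chi}$ be the measure on $\R\times\T$ obtained by
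restricting $\sigma$ to the set where $x(s)$ is finite and taking the image under $(s, \theta)\mapsto(x(s), \theta)$.
Since $\|Q_{a}[g]\|\le C_{a}\|g\|_{\infty}$, Lemma \ref{lem:block} with $r=\epsilon=0$ implies that
\begin{align}
Q_{a}[g] \in \Mac, \qquad \chi(Q_{a}[g])=\int g(x)e^{\ii a\theta}\,d\rho_{\chi}.
\label{eq:chi-rho}
\end{align}

\subsection{The scattering relation}

Multiplication by $\prod_{i<j}(z_{i}-z_{j})/|z_{i}-qz_{j}|$ is a unitary map from $\F_{k}$ onto
the space of antisymmetric functions with the norm $\|h\|^{2}=\frac{1}{k!}\int|h|^{2}\,d\theta$.
We identify the two spaces. Under this identification
\begin{align}
R(G)=\sum_{\pi \in \mathfrak{S}_{k}}\sgn(\pi)\,\pi\Big(G\,e^{\ii\Phi}\prod_{j=1}^{k}z_{j}^{k-j}\Big), \qquad
\Phi:=\sum_{i<j}\arg(1-qz_{j}/z_{i}).
\label{eq:flat}
\end{align}
In this way $\F_{k}$ becomes the space of $k$ fermions with the one-particle space $L^{2}(\T)$.
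The position operator of a fermion is $\hat{y}:=-\ii\,\partial/\partial\theta$.
For a bounded operator $T$ on $L^{2}(\T)$ we put $\mathrm{Av}(T):=k^{-1}\sum_{j}T_{j}$,
where $T_{j}$ acts on the $j$-th variable. Note that $\|\mathrm{Av}(T)\|\le\|T\|$.

Let $\mathcal{S}$ be the space of functions on $\R\times\T$ of the form
\begin{align*}
F(y, \theta)=\int\widehat{F}(\xi, \theta)\,e^{\ii\xi y}\,d\xi, \qquad \widehat{F} \in C_{c}(\R\times\T).
\end{align*}
It is a dense subspace of $C_{0}(\R\times\T)$. For $F \in \mathcal{S}$ we define
\begin{align*}
W(F):=\mathrm{Av}\Big(\int\widehat{F}(\xi, \theta)\,e^{\ii\xi\hat{y}/k}\,d\xi\Big).
\end{align*}
Both $\|W(F)\|$ and $\|F\|_{\infty}$ are at most $\int\sup_{\theta}|\widehat{F}(\xi, \theta)|\,d\xi$.

Given a character $\chi$, we set
\begin{align*}
Y(s, \theta):=x(s)+\int_{[0, s]\times\T}K(\theta-\theta')\,d\sigma(s', \theta'), \qquad
\beta_{\chi}(\theta):=\frac{1}{2}\int\left(K(\theta-\theta')-1\right)d\sigma(s', \theta').
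\end{align*}
Let $\nu_{\chi}$ be the image of $\sigma$, restricted to the set where $x(s)$ is finite, under
$(s, \theta)\mapsto(Y(s, \theta)-\beta_{\chi}(\theta), \theta)$.

\begin{thm}\label{thm:scattering}
For every $F \in \mathcal{S}$ the sequence $W(F)$ belongs to $\Mac$, and
$\chi(W(F))=\int F\,d\nu_{\chi}$ for every character $\chi$.
\end{thm}

\begin{proof}
By linearity and the above bounds, we may assume that $F=e^{\ii a\theta}g(y)$,
where $g(y)=\int\hat{g}(\xi)e^{\ii\xi y}d\xi$ and $\hat{g} \in C_{c}^{\infty}(\R)$.

\textit{Step 1: an exact formula.}
The operator $e^{\ii\xi\hat{y}/k}$ translates $\theta$ by $\xi/k$,
and $W(F)$ commutes with the antisymmetrization in \eqref{eq:flat}.
Applying it to $R_{\lambda}$, we obtain
\begin{align}
W(F)=\frac{1}{k}\sum_{j=1}^{k}\int\hat{g}(\xi)\,\big[z_{j}^{a}e^{\ii\Theta_{j}}\big]\,
e^{\ii\xi(\hat{x}_{j}+k-j)/k}\,d\xi,
\label{eq:W-exact}
\end{align}
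where $\Theta_{j}:=\Phi(\theta+\xi e_{j}/k)-\Phi(\theta)$.
From $\arg(1-qe^{\ii\theta})=-\sum_{n\ge 1}q^{n}\sin(n\theta)/n$ we get
\begin{align*}
\frac{\partial\Phi}{\partial\theta_{j}}=\frac{1}{2}\sum_{n\not=0}q^{|n|}z_{j}^{n}S_{j, -n}, \qquad
S_{j, m}:=\sum_{i\not=j}\sgn(i-j)z_{i}^{m}.
\end{align*}
Therefore
\begin{align*}
\Theta_{j}=\frac{\xi}{2}\sum_{n\not=0}\kappa_{n}\,z_{j}^{n}\,\frac{S_{j, -n}}{k}, \qquad
\kappa_{n}:=q^{|n|}\int_{0}^{1}e^{\ii n\xi u/k}\,du.
\end{align*}
We have $|\kappa_{n}|\le q^{|n|}$, and $\kappa_{n}\to q^{|n|}$ as $k\to\infty$, uniformly on the support of $\hat{g}$.
Expanding the exponential gives
\begin{align}
\big[z_{j}^{a}e^{\ii\Theta_{j}}\big]=\sum_{r\ge 0}\frac{(\ii\xi/2)^{r}}{r!}
\sum_{n_{1}, \ldots, n_{r}\not=0}\kappa_{n_{1}}\cdots\kappa_{n_{r}}
\Big[z_{j}^{a+n_{1}+\cdots+n_{r}}\prod_{l=1}^{r}\frac{S_{j, -n_{l}}}{k}\Big].
\label{eq:series}
\end{align}
The series of functions converges uniformly on $\T^{k}$, so \eqref{eq:series} holds on each $R_{\lambda}$.

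\textit{Step 2: a bound uniform in $k$.}
Put $O_{j, m}:=\sum_{i<j}z_{i}^{m}$ for $m>0$ and $O_{j, m}:=\sum_{i>j}z_{i}^{m}$ for $m<0$. Then
\begin{align}
S_{j, m}=\sgn(m)\left(p_{m}-z_{j}^{m}-2O_{j, m}\right).
\label{eq:inward}
\end{align}
Substitute \eqref{eq:inward} into $z_{j}^{b}\prod_{l}S_{j, m_{l}}$ and expand the sums $O_{j, m}$.
Each term is a product of power sums and of a monomial which is outward from $j$
and involves at most $r+1$ variables.
The power sums leave the bracket as operators $Q_{m}$, of norm at most $k$.
The monomial is controlled by Propositions \ref{prop:outward} and \ref{prop:norm}.
Using $1+|m+m'|\le(1+|m|)(1+|m'|)$ when two indices coincide, we find that
\begin{align*}
\Big\|\Big[z_{j}^{b}\prod_{l=1}^{r}\frac{S_{j, m_{l}}}{k}\Big]\Big\|\le
C_{0}(1+|b|)\prod_{l=1}^{r}4C_{0}(1+|m_{l}|).
\end{align*}
Hence the norms of the terms of order $r$ in \eqref{eq:series} add up to at most
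\begin{align*}
\frac{C_{0}(1+|a|)}{r!}\Big(2C_{0}|\xi|\sum_{n\not=0}q^{|n|}(1+|n|)^{2}\Big)^{r}.
\end{align*}
Thus \eqref{eq:series} converges absolutely in norm, uniformly in $k$, $j$ and $\xi \in \operatorname{supp}\hat{g}$.
We may therefore compute the class of $W(F)$ in $\mathfrak{B}$ term by term, and replace $\kappa_{n}$ by $q^{|n|}$.

\textit{Step 3: the individual terms.}
We claim that, for fixed $b, m_{1}, \ldots, m_{r}$ and uniformly in $j$,
\begin{align}
\Big\|\Big[z_{j}^{b}\prod_{l=1}^{r}\frac{S_{j, m_{l}}}{k}\Big]-
\frac{\widehat{S}_{j, m_{1}}}{k}\cdots\frac{\widehat{S}_{j, m_{r}}}{k}\,X_{j, b}\Big\|\longrightarrow 0
\qquad (k\to\infty).
\label{eq:factorize}
\end{align}
The identity \eqref{eq:inward} also holds for $\widehat{S}_{j, m}$, with $X_{i, m}$ in place of $z_{i}^{m}$.
Expand the first operator in \eqref{eq:factorize} as in Step 2, expand the second one in the same way,
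and then write $Q_{m}=\sum_{i}X_{i, m}$ in both.
Each becomes $k^{-r}$ times a sum of $O(k^{r})$ bounded terms.
The terms carry labels $(i_{1}, \ldots, i_{r})$, and corresponding terms have the same coefficient.

Suppose that $j, i_{1}, \ldots, i_{r}$ are at mutual distance more than $\ell$.
By Proposition \ref{prop:outward}, the two terms are then products of the same operators
$X_{j, b}, X_{i_{1}, m_{1}}, \ldots, X_{i_{r}, m_{r}}$, possibly in different orders.
By Corollary \ref{cor:local} (2), their difference tends to zero as $\ell\to\infty$.
There are only $O(\ell k^{r-1})$ other terms. This proves \eqref{eq:factorize}.

\textit{Step 4: summation.}
Insert \eqref{eq:series} and \eqref{eq:factorize} into \eqref{eq:W-exact}.
The integration over $\xi$ turns $(\ii\xi)^{r}e^{\ii\xi u}$ into $g^{(r)}(u)$.
Each term is then of the form treated in Lemma \ref{lem:block} with $\epsilon=1$.
Hence $W(F) \in \Mac$ and
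\begin{align*}
\chi(W(F))=\int e^{\ii a\theta}\sum_{r\ge 0}\frac{g^{(r)}(x(s)+s)}{r!}
\Big(\frac{1}{2}\sum_{n\not=0}q^{|n|}e^{\ii n\theta}\left(2\sigma_{-n}(s)-\sigma_{-n}(1)\right)\Big)^{r}d\sigma.
\end{align*}
The function $g$ is entire.
Where $x(s)$ is finite, the expression in the large parentheses is $Y(s, \theta)-\beta_{\chi}(\theta)-x(s)-s$.
Where $x(s)$ is infinite, the integrand vanishes.
Summing the Taylor series, we obtain $\int F\,d\nu_{\chi}$.
\end{proof}

\begin{cor}\label{cor:Pauli}
For every character $\chi$ it holds that $\nu_{\chi}\le dy\,d\theta$.
\end{cor}

\begin{proof}
Let $\varphi$ be a trigonometric polynomial and let $g \in C_{c}(\R)$ be nonnegative.
By uniform approximation of $g$, Theorem \ref{thm:scattering} gives
\begin{align*}
\chi\left(\mathrm{Av}(|\varphi|^{2}g(\hat{y}/k))\right)=\int|\varphi(\theta)|^{2}g(y)\,d\nu_{\chi}.
\end{align*}
The operator $|\varphi|^{2}g(\hat{y}/k)$ differs by $o(1)$ in norm from the positive operator
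$T=\overline{\varphi}\,g(\hat{y}/k)\,\varphi$.
On antisymmetric functions we have $\mathrm{Av}(T)\le k^{-1}\operatorname{tr}T$,
and $k^{-1}\operatorname{tr}T$ tends to $\int|\varphi|^{2}d\theta\int g\,dy$.
Hence $\int|\varphi|^{2}g\,d\nu_{\chi}\le\int|\varphi|^{2}d\theta\int g\,dy$ for all such $\varphi$ and $g$,
which implies the claim.
\end{proof}


\section{Generalized hydrodynamics of the $q$-Boson system}\label{sec:GHD}

\subsection{Setting}

\begin{defn}
Let $\rho$ be a probability measure on $\R\times\T$.
A sequence of unit vectors $\Psi_{k} \in \F_{k}$ has the \textit{profile} $\rho$ if
\begin{align*}
\lim_{k\to\infty}\Big\|\Big(Q_{a}[g]-\int g(x)e^{\ii a\theta}\,d\rho\Big)\Psi_{k}\Big\|=0
\end{align*}
for all $a\ge 0$ and $g \in C_{c}(\R)$.
\end{defn}

We write $K*$ for the convolution with $K$ in the variable $\theta$.
Recall that $K>0$ and $\int K\,d\theta=1$.

\begin{defn}
An \textit{occupation function} is a measurable function $n: \R\times\T\to[0, 1]$ with $\int n\,dy\,d\theta=1$,
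considered up to null sets. We put $M(y, \theta):=\int_{-\infty}^{y}n(y', \theta)\,dy'$.
A probability measure $\rho$ on $\R\times\T$ \textit{corresponds} to $n$ if, for every $x \in \R$,
the measure $\rho((-\infty, x]\times\,\cdot\,)$ has a density $N(x, \theta)$ and
\begin{align}
N(x, \theta)=M\big(x+(K*N)(x, \theta), \, \theta\big) \quad \hbox{for almost every } \theta.
\label{eq:fixed-point}
\end{align}
\end{defn}

The equation \eqref{eq:fixed-point} is of the type studied in \cite{HD}.
We need uniqueness also when $n$ attains the value one and $\rho$ has atoms in $x$.

\begin{lem}\label{lem:unique}
\begin{enumerate}
\item If $N, N' \in L^{1}(\T)$ solve \eqref{eq:fixed-point} at $x$ and $x'$, respectively, and $x<x'$, then $N\le N'$.
\item At most one measure corresponds to a given occupation function.
\item A given measure corresponds to at most one occupation function.
\end{enumerate}
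\end{lem}

\begin{proof}
(1)\, The function $M$ is nondecreasing and $1$-Lipschitz in $y$.
Hence $D:=N-N'$ is bounded and $D\le(K*D-(x'-x))^{+}$.
It follows that $\|D^{+}\|_{\infty}\le(\|D^{+}\|_{\infty}-(x'-x))^{+}$, and so $D^{+}=0$.

(2)\, This follows from (1), since $N(x, \cdot)$ is right continuous in $x$ with values in $L^{1}(\T)$.

(3)\, The function $y(x, \theta):=x+(K*N)(x, \theta)$ is increasing in $x$ and tends to $\pm\infty$ as $x\to\pm\infty$.
It jumps only at the countably many atoms of the first marginal of $\rho$.
For almost every $\theta$, the equation \eqref{eq:fixed-point} at rational $x$ and the continuity of $M$
determine $M(\cdot, \theta)$ outside the gaps $(y(x-, \theta), y(x, \theta))$.
At an atom $x$ put $J:=N(x, \cdot)-N(x-, \cdot)$.
The gap has length $(K*J)(\theta)$, and $M$ increases by $J(\theta)$ across it.
Hence $J\le K*J$. The two sides have the same integral, so they are equal.
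Therefore $n=1$ in the gap.
\end{proof}

For an occupation function $n$ we set
\begin{align*}
\beta_{n}:=\tfrac{1}{2}\left(K*M(\infty, \cdot)-1\right), \qquad
\nu_{n}:=n(y+\beta_{n}(\theta), \theta)\,dy\,d\theta.
\end{align*}
The second marginal of $\nu_{n}$ is $M(\infty, \theta)\,d\theta$.
Hence $\nu_{n}$ determines $\beta_{n}$, and therefore $n$.

\begin{lem}\label{lem:chi}
Let $\chi$ be a character of $\Mac$ such that $\rho_{\chi}$ or $\nu_{\chi}$ has total mass one.
Then there is an occupation function $n$ such that $\nu_{\chi}=\nu_{n}$ and $\rho_{\chi}$ corresponds to $n$.
\end{lem}

\begin{proof}
The assumption means that $x(s)$ is finite for $0<s<1$.
By Corollary \ref{cor:Pauli}, the image of $\sigma$ under $(s, \theta)\mapsto(Y(s, \theta), \theta)$
has a density $n$, which is an occupation function.
The second marginal of $\sigma$ is $M(\infty, \theta)\,d\theta$.
Thus $\beta_{\chi}=\beta_{n}$ and $\nu_{\chi}=\nu_{n}$.

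Fix $x_{0} \in \R$, and let $s_{0}$ be the Lebesgue measure of $\{s \,|\, x(s)\le x_{0}\}$.
The measure $\rho_{\chi}((-\infty, x_{0}]\times\,\cdot\,)=\sigma([0, s_{0}]\times\,\cdot\,)$ has a density $N(\theta)$.
Since $K>0$, we have $Y(s, \theta)\le x_{0}+(K*N)(\theta)$ for $s<s_{0}$,
and $Y(s, \theta)>x_{0}+(K*N)(\theta)$ for $s>s_{0}$.
Therefore $N(\theta)=M(x_{0}+(K*N)(\theta), \theta)$ for almost every $\theta$.
\end{proof}

\begin{prop}\label{prop:dictionary}
Let $\Psi_{k} \in \F_{k}$ be unit vectors. For an occupation function $n$ consider the condition
\begin{align}
\lim_{k\to\infty}\Big\|\Big(W(F)-\int F\,d\nu_{n}\Big)\Psi_{k}\Big\|=0 \quad \hbox{for all } F \in \mathcal{S}.
\label{eq:Wigner}
\end{align}
\begin{enumerate}
\item If $\Psi_{k}$ has the profile $\rho$, then $\rho$ corresponds to an occupation function $n$, and \eqref{eq:Wigner} holds.
\item If \eqref{eq:Wigner} holds, then $\Psi_{k}$ has a profile, and it corresponds to $n$.
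\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal{U}$ be a free ultrafilter on the positive integers.
The functional $A\mapsto\lim_{\mathcal{U}}\langle\Psi_{k}, A_{k}\Psi_{k}\rangle$ is a state on $\Mac$.
It is therefore given by a probability measure $\mathbb{P}$ on the compact space of characters.
For $A \in \Mac$ and $\zeta \in \mathbb{C}$ we have
\begin{align*}
\lim_{\mathcal{U}}\|(A_{k}-\zeta)\Psi_{k}\|^{2}=\int|\chi(A)-\zeta|^{2}\,d\mathbb{P}(\chi).
\end{align*}
This limit vanishes if and only if $\chi(A)=\zeta$ on the support of $\mathbb{P}$, which is not empty.

(1)\, By \eqref{eq:chi-rho} we have $\rho_{\chi}=\rho$ on the support.
By Lemma \ref{lem:chi} and Lemma \ref{lem:unique} (3),
the measure $\rho$ corresponds to a unique $n$, and $\nu_{\chi}=\nu_{n}$ on the support.
Theorem \ref{thm:scattering} gives \eqref{eq:Wigner} along $\mathcal{U}$.
Since $n$ does not depend on $\mathcal{U}$, the limit holds along the full sequence.

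(2)\, By Theorem \ref{thm:scattering} we have $\nu_{\chi}=\nu_{n}$ on the support.
By Lemma \ref{lem:chi}, each $\rho_{\chi}$ corresponds to $n$.
By Lemma \ref{lem:unique} (2), this measure depends neither on $\chi$ nor on $\mathcal{U}$.
Now \eqref{eq:chi-rho} shows that it is the profile of $\Psi_{k}$.
\end{proof}

\subsection{Derivation of the hydrodynamic equation}

Let $E \in C^{1}(\T)$ be real, and let $H_{E}$ be the multiplication by $\sum_{j}E(\theta_{j})$ on $\F_{k}$.
The Hamiltonian \eqref{eq:H} is the case $E=2\cos\theta$.
The velocity of a single particle is $v:=-E'$.
The sign is due to our convention that $e^{\ii\theta}$ represents the shift to the right.

\begin{thm}\label{thm:main}
Suppose that the unit vectors $\Psi_{k} \in \F_{k}$ have the profile $\rho_{0}$.
Then $\rho_{0}$ corresponds to a unique occupation function $n_{0}$.
For every $t \in \R$, the vectors $e^{-\ii ktH_{E}}\Psi_{k}$ have a profile $\rho_{t}$.
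It is the unique probability measure whose cumulative density $N_{t}$ satisfies
\begin{align}
N_{t}(x, \theta)=M_{0}\big(x-tv(\theta)+(K*N_{t})(x, \theta), \, \theta\big)
\label{eq:solution}
\end{align}
for every $x$ and almost every $\theta$, where $M_{0}(y, \theta)=\int_{-\infty}^{y}n_{0}(y', \theta)\,dy'$.
\end{thm}

\begin{proof}
By Proposition \ref{prop:dictionary} (1), the function $n_{0}$ exists, and $\Psi_{k}$ satisfies \eqref{eq:Wigner} with $n=n_{0}$.
Put $U:=e^{-\ii ktH_{E}}$ and $F_{t}(y, \theta):=F(y+tv(\theta), \theta)$.
If $F \in \mathcal{S}$, then $F_{t} \in \mathcal{S}$ and $\widehat{F_{t}}=e^{\ii\xi tv(\theta)}\widehat{F}$.
The operator $U^{*}W(F)U$ is obtained from $W(F)$ by multiplying $\widehat{F}(\xi, \theta)$ by
\begin{align*}
\exp\big(\ii kt(E(\theta)-E(\theta+\xi/k))\big).
\end{align*}
This factor tends to $e^{\ii\xi tv(\theta)}$ uniformly on the support of $\widehat{F}$. Hence
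\begin{align*}
\lim_{k\to\infty}\|U^{*}W(F)U-W(F_{t})\|=0.
\end{align*}
Set $n_{t}(y, \theta):=n_{0}(y-tv(\theta), \theta)$.
Then $\beta_{n_{t}}=\beta_{n_{0}}$, and so $\int F_{t}\,d\nu_{n_{0}}=\int F\,d\nu_{n_{t}}$.
It follows that $U\Psi_{k}$ satisfies \eqref{eq:Wigner} with $n=n_{t}$.
By Proposition \ref{prop:dictionary} (2), it has a profile which corresponds to $n_{t}$.
This is the equation \eqref{eq:solution}. Uniqueness follows from Lemma \ref{lem:unique}.
\end{proof}

The same proof applies to density matrices $\omega_{k}$, with $\operatorname{tr}(\omega_{k}A^{*}A)$ in place of $\|A\Psi_{k}\|^{2}$.

The equation \eqref{eq:solution} makes sense even if $\rho_{t}$ has atoms in $x$.
Under a mild condition no atom occurs, and we recover the differential equation.

\begin{cor}\label{cor:PDE}
In Theorem \ref{thm:main}, suppose that $n_{0}\le 1-\delta$ on $\R\times A$
for some $\delta>0$ and some set $A\subset\T$ of positive measure.
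Then $\rho_{t}$ has a density $\rho(t, x, \theta)$ which is bounded uniformly in $t$.
It satisfies \eqref{eq:GHD} in the sense of distributions,
where $\veff$ is the unique bounded solution of \eqref{eq:veff}.
\end{cor}

\begin{proof}
Put $u(t, x, \theta):=(K*N_{t})(x, \theta)$, and let $\Delta$ denote the increment between two points $(t, x)$.
From \eqref{eq:solution} we get
\begin{align*}
\|\Delta u\|_{\infty}\le\big(1-\delta|A|\min K\big)\big(|\Delta x|+\|v\|_{\infty}|\Delta t|+\|\Delta u\|_{\infty}\big).
\end{align*}
Hence $u$ is Lipschitz in $(t, x)$, uniformly in $\theta$.
So is $N_{t}$, if we define it everywhere by the right hand side of \eqref{eq:solution}.
Thus $\rho:=\partial_{x}N$ and $J:=-\partial_{t}N$ are bounded, and $\partial_{t}\rho+\partial_{x}J=0$.

The function $x-tv+u$ increases in $x$ with slope at least one.
Therefore, for almost every $(t, x, \theta)$, its value is a point at which
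$M_{0}(\cdot, \theta)$ is differentiable. Denote the derivative by $n$. The chain rule gives
\begin{align*}
\rho=n\,(1+K*\rho), \qquad J=n\,(v+K*J).
\end{align*}
Set $\veff:=(v+K*J)/(1+K*\rho)$. Then $J=\veff\rho$ and
\begin{align*}
(1+K*\rho)\,\veff=v+K*(\veff\rho),
\end{align*}
which is \eqref{eq:veff}.
The bounded solution is unique because $f\mapsto K*(f\rho)/(1+K*\rho)$ is a strict contraction of $L^{\infty}(\T)$.
\end{proof}

\subsection{Examples}

First we show that all the initial data allowed by the Pauli bound actually occur.

\begin{prop}
Every occupation function $n$ corresponds to the profile of some sequence of unit vectors.
\end{prop}

\begin{proof}
Put $\ell=\lfloor\sqrt{k}\rfloor$. The functions
\begin{align*}
\varphi_{p, m}(\theta):=\ell^{-1/2}\sum_{y=p\ell}^{p\ell+\ell-1}e^{\ii y(\theta-2\pi m/\ell)}
\qquad (p \in \Z, \ 0\le m<\ell)
\end{align*}
form an orthonormal basis of $L^{2}(\T)$.
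Attach the point $(p\ell/k, 2\pi m/\ell)$ to $\varphi_{p, m}$.
These points form a grid with $k$ points per unit of $dy\,d\theta$.
Since $\nu_{n}$ is a probability measure with density at most one,
we can choose $k$ distinct points whose empirical measure tends to $\nu_{n}$.
Let $\Psi_{k}$ be the Slater determinant of the corresponding functions.

Let $F=e^{\ii a\theta}g(y) \in \mathcal{S}$ and $T=e^{\ii a\theta}g(\hat{y}/k)$.
Then $\langle\varphi_{p, m}, T\varphi_{p, m}\rangle=F(p\ell/k, 2\pi m/\ell)+o(1)$ uniformly in $p$ and $m$.
Hence $\zeta_{k}:=\langle\Psi_{k}, W(F)\Psi_{k}\rangle$ tends to $\int F\,d\nu_{n}$.
For a Slater determinant we have $\|(W(F)-\zeta_{k})\Psi_{k}\|^{2}\le\|T\|^{2}/k$.
By density \eqref{eq:Wigner} holds, and Proposition \ref{prop:dictionary} (2) applies.
\end{proof}

Next we consider states with fixed occupation numbers, which need not be close to local equilibrium.

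\begin{prop}\label{prop:Fock}
Suppose that the configurations $\lambda=\lambda^{(k)}$ satisfy $k^{-1}\sum_{j}\delta_{\lambda_{j}/k}\to\mu$ weakly,
where $\mu$ is a probability measure on $\R$.
Then $|\lambda\rangle$ has the profile $\mu(dx)\,d\theta$.
\end{prop}

\begin{proof}
The case $a=0$ of the definition is the assumption. Let $a\ge 1$.
By Proposition \ref{prop:local} (1), each coefficient of the vector $Q_{a}[g]|\lambda\rangle$ is at most
$k^{-1}\|g\|_{\infty}\sum_{m}\Gamma_{a}(m)$ in absolute value.
By Corollary \ref{cor:local} (1), the sum of the absolute values of the coefficients is bounded.
Hence $\|Q_{a}[g]|\lambda\rangle\|^{2}=O(1/k)$.
\end{proof}

If $\mu$ has a bounded density $\varrho$, then $n_{0}$ takes the value $\varrho(x)/(1+\varrho(x))$
at $y=x+\int_{-\infty}^{x}\varrho$. Thus Corollary \ref{cor:PDE} applies to these states.

Finally, put all $k$ particles at the origin and let them evolve under \eqref{eq:H}.
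The resulting condensate evaporates at a constant rate.

\begin{cor}
Let $\Psi_{k}=|0, \ldots, 0\rangle$ and $E=2\cos\theta$. For $0\le t\le(1-q)/4$ it holds that
\begin{align*}
\rho_{t}(\{0\}\times\T)=1-\frac{4t}{1-q}.
\end{align*}
\end{cor}

\begin{proof}
By Proposition \ref{prop:Fock} we have $\rho_{0}=\delta_{0}\otimes d\theta$, and hence $M_{0}(y, \theta)=\min(y^{+}, 1)$.
Put $\tau=2t/(1-q)\le 1/2$.
Since $v=2\sin\theta$ and $K*\sin=q\sin$, the solutions of $N=-tv+K*N$ are
the functions $N^{c}:=c-\tau\sin\theta$ with a constant $c$.
For $\tau\le c\le 1-\tau$ they solve \eqref{eq:solution} at $x=0$.

The function $N:=N_{t}(0-, \cdot)$ also solves \eqref{eq:solution} at $x=0$,
and $N\le N^{\tau}\le 1$ by Lemma \ref{lem:unique} (1).
Hence $N=(-tv+K*N)^{+}$.
The functions $N$ and $-tv+K*N$ have the same integral, so they are equal.
Thus $N=N^{c}$ for some $c$, and $0\le N\le N^{\tau}$ forces $c=\tau$.
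In the same way we get $N_{t}(0, \cdot)=N^{1-\tau}$.
The mass of the atom is therefore $1-2\tau$.
\end{proof}


\end{document}
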